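# Oscillation and cohesiveness: Flood's principle $\mathsf{RKL}^{(1)}$ is Ramsey's theorem for pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in $\mathsf{RCA}_0$ that Flood's principle $\mathsf{RKL}^{(1)}$ and the increasing polarized Ramsey theorem for pairs are equivalent to Ramsey's theorem for pairs, and that the Erdős–Moser theorem implies the cohesiveness principle. We construct a $\Delta^0_3$ set such that every infinite subset of it or of its complement has jump of PA degree over $\emptyset'$. This answers questions of Flood and of Patey. The method also gives a computable coloring of pairs for which every infinite set either realizes all finite patterns or computes a p-cohesive set.

## 1. Introduction

An infinite set $C$ is *cohesive* for a family $R=(R_k)_{k\in\mathbb N}$ if, for each $k$, one of $C\cap R_k$ and $C\setminus R_k$ is finite. It is *p-cohesive* if it is cohesive for the primitive recursive sets. The principle $\mathsf{COH}$ says that every family has a cohesive set. Over $\mathsf{RCA}_0$, Ramsey's theorem for pairs $\mathsf{RT}^2_2$ is equivalent to $\mathsf{SRT}^2_2+\mathsf{COH}$, where $\mathsf{SRT}^2_2$ is its restriction to stable colorings [CJS]. A set computes a p-cohesive set if and only if its jump has PA degree over $\emptyset'$ [JS].

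We consider the following principles.

* $\mathsf{RKL}^{(1)}$ [F]: for every infinite set $\Sigma$ of binary strings there are an infinite set $H$ and a color $i$ such that, for arbitrarily long initial segments $\tau$ of members of $\Sigma$, we have $\tau(x)=i$ for all $x\in H$ below $|\tau|$. The scheme $\mathsf{RKL}^{(<\omega)}$ asserts the same for all arithmetically definable infinite binary trees.
* $\mathsf{IPT}^2_2$ [DH]: for every $\varphi:[\mathbb N]^2\to2$ there are infinite sets $H_1,H_2$ such that $\varphi(x,y)$ is constant for $x\in H_1$, $y\in H_2$, $x<y$.
* $\mathsf{EM}$: every infinite tournament has an infinite transitive subtournament.
* $\mathsf D^n_2$: every $\Delta^0_n$ set or its complement has an infinite subset.

### Three questions and the previous results

**Does $\mathsf{RKL}^{(1)}$, or even $\mathsf{RKL}^{(<\omega)}$, imply $\mathsf{RT}^2_2$?** Flood [F] asked this. He proved $\mathsf{RT}^2_2\to\mathsf{RKL}^{(1)}$, and Yokoyama proved $\mathsf{RKL}^{(1)}\to\mathsf{SRT}^2_2$ (see [F]). The same problem arises for the principle $\mathsf{IPT}^2_2$ of Dzhafarov and Hirst. By [DH, CLY, CJS], $\mathsf{RCA}_0$ proves
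$$\mathsf{RT}^2_2\to\mathsf{IPT}^2_2\to\mathsf{SRT}^2_2\to\mathsf B\Sigma^0_2. \tag{1}$$
Patey showed that $\mathsf{IPT}^2_2$ yields diagonally noncomputable (DNC) functions relative to $\emptyset'$, and so does not follow from $\mathsf{SRT}^2_2$. He also noted its equivalence with the relativized Ramsey-type König's lemma. See [P, §2].

**Is there a set $A$ such that every infinite subset of $A$ or of its complement has jump of PA degree over $\emptyset'$?** Flood [F] asked this for arithmetical $A$, and Patey [P, §2] for arbitrary $A$. The strongest known results pointed toward a negative answer. For every $A$ there is such a subset of non-PA degree (Liu [L]), and one of non-high degree (Monin and Patey [MP1]). No $\Delta^0_2$ set $A$ works, by the theorem with which Monin and Patey built an $\omega$-model of $\mathsf{SRT}^2_2+\neg\mathsf{COH}$ [MP2].

**Does $\mathsf{EM}$ imply $\mathsf{COH}$?** This is asked in [P, §4]. Patey proved that $\mathsf{EM}$ implies the disjunction of $\mathsf{COH}$ and the stable thin set theorem. For the wider class of statements asserting that some finite pattern can be avoided, Mimouni and Patey [MiP] obtained DNC functions relative to $\emptyset'$ as a common lower bound.

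### New results

The answer to all three questions is yes.

**Theorem 1.** *The following are provable in $\mathsf{RCA}_0$.*

*(a) $\mathsf{RKL}^{(1)}$, $\mathsf{IPT}^2_2$ and $\mathsf{RT}^2_2$ are equivalent. In particular, $\mathsf{RKL}^{(<\omega)}$ implies $\mathsf{RT}^2_2$.*

*(b) $\mathsf{EM}$ implies $\mathsf{COH}$.*

A *finite pattern* is a map $q:[r]^2\to\mathbb N$. A set *realizes* $q$ under a coloring $f$ if it contains $x_0<\dots<x_{r-1}$ with $f(x_i,x_j)=q(i,j)$ for all $i<j<r$.

**Theorem 2.** *For every family $R$ there is an $R$-computable $f:[\mathbb N]^2\to\mathbb N$ such that the following hold for every $X\ge_T R$ that computes no $R$-cohesive set.*

*(a) For all infinite $X$-computable sets $A,B$ and every $k$, there is an infinite $X$-computable $A'\subseteq A$ such that, for every $x\in A'$ and $i<k$, infinitely many $y\in B$ satisfy $f(x,y)=i$.*

*(b) Every infinite $X$-computable set realizes every finite pattern under $f$.*

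**Theorem 3.** *For every family $R$ there is a $\Delta^0_3(R)$ function $g:\mathbb N\to\mathbb N$ such that $H\oplus R$ computes an $R$-cohesive set whenever $H$ is infinite and $g[H]\neq\mathbb N$.*

*In particular, there is a $\Delta^0_3$ set $A$ such that every infinite subset of $A$ or of its complement has jump of PA degree over $\emptyset'$.*

Thus $\mathsf{COH}$ is omnisciently computably reducible to the pigeonhole principle $\mathsf{RT}^1_2$. This was open even with $\mathsf{SRT}^2_2$ in place of $\mathsf{RT}^1_2$ [DP]. By [MP2], $\Delta^0_3$ cannot be lowered to $\Delta^0_2$. Section 7 gives further consequences, including ones for the thin set and free set theorems.

### Method

Suppose $R$ has no cohesive set. We attach to each number a binary array. Each row runs through $R$ at its own speed, and some rows eventually stop. We choose the stopping rows so that any two infinite sets contain elements that agree increasingly well on all sufficiently high rows. The remaining rows split every infinite set. We then color a pair by counting oscillations between its two arrays, and apply a parity identity to four interleaved sets.

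Counting oscillations to defeat partition relations is an idea of Todorcevic [T]. The choice of stopping rows is inspired by Dekker's hypersimple sets [D]. The passage from a $\Delta^0_2$ path to a cohesive set comes from [JS].

## 2. Splitting and merging

In Sections 2 and 3 we work in a model $\mathcal M$ of $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$ containing a family $R$ that has **no cohesive set in $\mathcal M$**. Sets and functions belong to $\mathcal M$ unless they are only said to be definable. For Theorems 2 and 3 it suffices to consider the $\omega$-model $\{Y:Y\le_T X\}$.

We use the following standard facts [HP, H].

* $\mathsf B\Sigma^0_2$ is equivalent to the infinite pigeonhole principle for arbitrarily many colors. It implies $\Delta^0_2$ induction and the closure of $\Sigma^0_2$ and $\Pi^0_2$ under bounded quantifiers.
* $\mathsf I\Sigma^0_2$ gives the $\Pi^0_2$ least number principle, bounded $\Sigma^0_2$ comprehension, and primitive recursion on $\Delta^0_2$-definable functions.

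A *sequence in $A$* is a strictly increasing function $\mathbb N\to A$. With Cantor's pairing function, we call $p=\langle n,k\rangle$ a *position in row $n$*. Note that $n\le p$.

Fix a $\Pi^0_2$ formula $\forall i\,\exists j\,\theta(n,i,j)$ with $\theta$ bounded, to be specified in Lemma 5. Call row $n$ *live* if the formula holds and *dead* otherwise. Put
$$e_n(x)=\max\{w\le x:\ \forall i<w\ \exists j<x\ \theta(n,i,j)\}.$$
Each $e_n$ is nondecreasing. It is unbounded if $n$ is live and eventually constant if $n$ is dead. Attach to each number $x$ the infinite binary word $\hat x$ given by
$$\hat x(\langle n,k\rangle)=R_k(e_n(x)).$$
Call $M$ *admissible* if some row $n\ge M$ is live.

**Lemma 4 (splitting).** *If $M$ is admissible and $A$ is infinite, there is a position $p$ in a row $\ge M$ such that $\hat x(p)$ takes each of the values $0,1$ for infinitely many $x\in A$.*

*Proof.* Let $n\ge M$ be live. Since $e_n$ is nondecreasing and unbounded, the image $e_n[A]$ exists and is infinite. It is not cohesive, so it has infinite intersection with some $R_k$ and with its complement. Take $p=\langle n,k\rangle$. ∎

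Say that infinite sets $A,B$ *merge at $M$* if for every $t$ there are $x\in A$ and $y\in B$, both greater than $t$, such that $\hat x$ and $\hat y$ agree at all positions $p\le t$ in rows $\ge M$. This is a $\Pi^0_2$ property of $M$.

For sequences $a,b$, write $a\sim_M b$ if $\widehat{a_t}(p)=\widehat{b_t}(p)$ whenever $p\le t$ lies in a row $\ge M$. This is an equivalence relation. It is preserved when $M$ increases and when we pass to subsequences along a common set of indices. If $A,B$ merge at $M$, a recursive search gives sequences $a$ in $A$ and $b$ in $B$ with $a\sim_M b$.

**Lemma 5 (merging).** *The formula defining liveness can be chosen so that any two infinite sets merge at some admissible $M$. If $\mathcal M\models\mathsf I\Sigma^0_2$, we can use one fixed formula whose only parameter is $R$.*

*Proof.* By $\mathsf B\Sigma^0_2$ we have the following fact.

> $(*)$ If all rows in $[M,t]$ are dead, then for all sufficiently large $x,y$, the words $\hat x,\hat y$ agree at all positions $p\le t$ in rows $\ge M$.

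*Case 1: $\mathsf I\Sigma^0_2$ holds.* For a binary string $\sigma$, consider the cell
$$R_\sigma=\{x:\forall k<|\sigma|\ R_k(x)=\sigma(k)\}.$$
Say that $t$ *settles* $m$ if every cell of length $m$ containing an element $\ge t$ is infinite. This is $\Pi^0_2$. By $\mathsf I\Sigma^0_2$, each $m$ is settled by a least number $\mu(m)$. The definable function $\mu$ is nondecreasing.

The graph of $\mu$ is $\Pi^0_2$. Indeed, $t=\mu(m)$ if and only if $t$ settles $m$ and either $t=0$ or the cell of length $m$ containing $t-1$ has no element $\ge t$.

Let the live rows be the numbers $n_m=\langle m,\mu(m)\rangle$. They increase strictly with $m$, and every $M$ is admissible.

Suppose that $A,B$ merge at no $M$. Let $w(M)$ be the least $t$ witnessing that they do not merge at $M$. Then $w$ is total and $\Delta^0_2$-definable. By $(*)$, each interval $[M,w(M)]$ contains a live row. Define a $\Delta^0_2$ function $h$ by
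$$h(0)=0,\qquad h(m+1)=w(h(m))+1.$$
Each interval $[h(m),h(m+1))$ contains a live row, so $\Pi^0_2$ induction gives $n_m<h(m+1)$. Hence $\mu(m)<h(m+1)$, and $R_\sigma$ is infinite if and only if it has an element $\ge h(|\sigma|+1)$. Thus "$R_\sigma$ is infinite" is $\Delta^0_2$.

For each $m$, take the lexicographically least $\sigma$ of length $m$ with $R_\sigma$ infinite. These strings form a $\Delta^0_2$-definable path $P$. By the limit lemma, write $P(k)=\lim_s P_s(k)$. By $\mathsf B\Sigma^0_2$, each initial segment of $P_s$ stabilizes. We can therefore search for $x_0<x_1<\cdots$ such that $x_t\in R_{P_s\restriction t}$ for some $s\ge t$. For each $k$ we have $R_k(x_t)=P(k)$ for all large $t$. So $\{x_t:t\in\mathbb N\}$ is a cohesive set in $\mathcal M$, a contradiction.

*Case 2: $\mathsf I\Sigma^0_2$ fails.* Then there is a proper $\Sigma^0_2$-definable cut $I$, that is, a proper initial segment containing $0$ and closed under successor. Fix $z\notin I$. Let $n$ be live if and only if $n\le z$ and $z-n\notin I$. This is $\Pi^0_2$, and the admissible numbers are exactly the live ones.

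Let $A,B$ be infinite. If $k\in I$, all rows $\ge z-k$ are dead, so $A,B$ merge at $z-k$ by $(*)$. If they merged at no admissible number, we would have
$$k\in I\iff k\le z\text{ and }A,B\text{ merge at }z-k.$$
Then $I$ would be $\Delta^0_2$, contradicting $\Delta^0_2$ induction. ∎

From now on liveness is as in Lemma 5. In particular, $0$ is admissible.

## 3. The oscillation coloring

Let $\sigma,\tau$ be binary strings of equal length. If they differ at some position in a row $\ge n$, let $p$ be the least such position and put $s_n(\sigma,\tau)=\sigma(p)$. Otherwise put $s_n(\sigma,\tau)=0$. Thus $s_n(\sigma,\tau)=1$ exactly when $\sigma$ is lexicographically greater than $\tau$ after the rows below $n$ are deleted. Define
$$c_M(\sigma,\tau)=\sum_{n<M}s_n(\sigma,\tau)\bigl(1-s_{n+1}(\sigma,\tau)\bigr),$$
and for $x<y$ define
$$c(x,y)=c_x(\hat x\restriction x,\ \hat y\restriction x).$$
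For strings of length $x$ we have $s_n=0$ for all $n\ge x$. So $c(x,y)$ counts all occurrences of $10$ in $s_0s_1s_2\cdots$, and $c(x,y)\le x$.

**Lemma 6.** *Let $\sigma,\tau,\tau'$ have length $L$, and suppose that $\sigma$ differs from each of $\tau,\tau'$ somewhere in the rows $\ge M$. Let $L\le x<y,y'$, where $\hat x,\hat y,\widehat{y'}$ extend $\sigma,\tau,\tau'$ respectively. If $\hat y$ and $\widehat{y'}$ agree at all positions $p<x$ in rows $\ge M$, then*
$$c(x,y')-c(x,y)=c_M(\sigma,\tau')-c_M(\sigma,\tau).$$

*Proof.* For $n\le M$, the bits $s_n$ for the pairs $(x,y)$ and $(x,y')$ are decided below $L$. They equal $s_n(\sigma,\tau)$ and $s_n(\sigma,\tau')$ respectively. For $n\ge M$, the two pairs have the same bit $s_n$. So the terms with $n\ge M$ cancel, and the others give the stated difference. ∎

Call infinite sets $A_1,\dots,A_r$ *$N$-ordered* if there are strings $\sigma_1,\dots,\sigma_r$ of equal length such that $\hat x$ extends $\sigma_j$ for all $x\in A_j$, and $s_N(\sigma_k,\sigma_j)=1$ whenever $j<k$. Such sets are disjoint, and they remain $N$-ordered when replaced by infinite subsets.

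**Lemma 7.** *If $N$ is admissible and $r$ is a standard positive integer, every infinite set has $N$-ordered subsets $A_1,\dots,A_r$.*

*Proof.* Apply Lemma 4 $r-1$ times. This gives $r$ infinite subsets, any two of which have opposite constant values at some position in a row $\ge N$. Choose $L$ above all these positions. By the pigeonhole principle, thin each subset so that $\hat x\restriction L$ is constant on it. Now list the subsets in lexicographic order on the rows $\ge N$. ∎

Call a pair of sequences $(a,b)$ *$N$-aligned* if:

1. $N$ is admissible and $a\sim_N b$;
2. if $N>0$, there are strings $\alpha,\beta$ of equal length, differing somewhere in the rows $\ge N-1$, such that every $\widehat{a_t}$ extends $\alpha$ and every $\widehat{b_t}$ extends $\beta$.

In particular, $(a,a)$ is always $0$-aligned. The next lemma is the core of the paper.

**Lemma 8 (four sets).** *Let $(a,b)$ be $N$-aligned. Let $A_1,A_2,A_3,A_4$ be $N$-ordered subsets of the range of $a$, and put $B_j=\{b_t:a_t\in A_j\}$. There are infinite sets $A'_j\subseteq A_j$, sequences $b^j$ in $B_j$, and integers $d_j$ such that*
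$$d_1+d_2+d_3+d_4\ \text{ is odd}$$
*and, for all $x\in A'_j$ and $u>x$,*
$$\begin{aligned}
c(x,b^4_u)-c(x,b^2_u)&=d_j&&(j=1,3),\\
c(x,b^3_u)-c(x,b^1_u)&=d_j&&(j=2,4).
\end{aligned}$$

*Proof.* Apply Lemma 5 to $A_1,A_3$ and to $A_2,A_4$. Let $M$ be the largest of $N$ and the two numbers obtained. Then $M$ is admissible, and there are sequences $a^j$ in $A_j$ with
$$a^1\sim_M a^3,\qquad a^2\sim_M a^4.$$
Let $b^j$ be the subsequence of $b$ corresponding to the subsequence $a^j$ of $a$. Then $a^j\sim_N b^j$. Consequently $b^1\sim_M b^3$ and $b^2\sim_M b^4$.

These relations survive if we thin the *odd group* $(a^1,b^1,a^3,b^3)$ along one infinite set of indices and the *even group* $(a^2,b^2,a^4,b^4)$ along another.

Apply Lemma 4 to $M$ and the range of $a^1$, obtaining a position $p$. Thin the even group so that $\widehat{a^2_u}(p)$ is constant. Then thin the odd group so that $\widehat{a^1_u}(p)$ has the opposite constant value.

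Choose $L$ greater than $p$ and than the lengths of the strings witnessing alignment and $N$-ordering. Thin both groups again so that all terms are at least $L$ and the strings
$$\alpha_j=\widehat{a^j_u}\restriction L,\qquad \beta_j=\widehat{b^j_u}\restriction L$$
do not depend on $u$. We now have:

* (i) $\alpha_j$ and $\beta_j$ agree on the rows $\ge N$.
* (ii) On the rows $\ge M$, the four strings with odd index coincide, the four strings with even index coincide, and these two restrictions are different.
* (iii) For $j\ne k$, $s_N(\alpha_j,\beta_k)=1$ if and only if $j>k$.
* (iv) For $n<N$, $s_n(\alpha_j,\beta_k)=s_n(\alpha,\beta)$ for all $j,k$.

For $j,k$ of opposite parity, put $C_{jk}=c_M(\alpha_j,\beta_k)$. Let $A'_j$ be the range of $a^j$. By (ii) and Lemma 6, the required equations hold with
$$d_j=C_{j4}-C_{j2}\quad(j=1,3),\qquad d_j=C_{j3}-C_{j1}\quad(j=2,4).$$
It remains to show that the sum of the eight numbers $C_{jk}$ is odd.

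Fix $j\in\{1,3\}$ and $k\in\{2,4\}$. Write $s_n=s_n(\alpha_j,\beta_k)$ and $s'_n=s_n(\alpha_k,\beta_j)$. By (iv), $s'_n=s_n$ for $n<N$. By (i) and (ii), $s'_n=1-s_n$ for $N\le n\le M$. Let $\lambda=s_{N-1}(\alpha,\beta)$ if $N>0$, and $\lambda=0$ if $N=0$. We compute $C_{jk}+C_{kj}$ modulo $2$, term by term.

* Each $n<N-1$ contributes two equal terms, which cancel.
* If $N>0$, then $n=N-1$ contributes $\lambda(1-s_N)+\lambda s_N=\lambda$.
* Each $n$ with $N\le n<M$ contributes $s_n(1-s_{n+1})+(1-s_n)s_{n+1}\equiv s_n+s_{n+1}$.

The last contributions telescope, so
$$C_{jk}+C_{kj}\equiv\lambda+s_N(\alpha_j,\beta_k)+s_M(\alpha_j,\beta_k)\pmod 2.$$
Sum this over $(j,k)=(1,2),(1,4),(3,2),(3,4)$. The four copies of $\lambda$ cancel. By (ii), the four values of $s_M$ are equal, so they cancel too. By (iii), $s_N$ equals $1$ only for $(j,k)=(3,2)$. The total is odd. ∎

Say that an ordered pair $(A,B)$ of infinite sets has *type* $\varepsilon\in\{0,1\}$ if, for each $x\in A$, we have $c(x,y)\equiv\varepsilon\pmod2$ for all sufficiently large $y\in B$. Types are inherited by infinite subsets.

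**Corollary 9.** *Suppose that $A_1,\dots,A_4$ are $0$-ordered and that each pair $(A_j,A_k)$ with $j\ne k$ has a type $\varepsilon_{jk}$. Then the sums $\varepsilon_{jk}+\varepsilon_{kj}$ do not all have the same parity.*

*Proof.* Apply Lemma 8 with $N=0$ and $a_t=b_t=t$, so that $B_j=A_j$. Taking $x\in A'_j$ and $u$ large gives $d_j\equiv\varepsilon_{j2}+\varepsilon_{j4}$ for odd $j$, and $d_j\equiv\varepsilon_{j1}+\varepsilon_{j3}$ for even $j$. Hence
$$\sum_{j\in\{1,3\},\ k\in\{2,4\}}(\varepsilon_{jk}+\varepsilon_{kj})$$
is odd. A sum of four numbers of the same parity is even. ∎

## 4. Proof of Theorem 1

### $\mathsf{IPT}^2_2$ implies $\mathsf{COH}$

Suppose that $\mathcal M\models\mathsf{RCA}_0+\mathsf{IPT}^2_2+\neg\mathsf{COH}$. By (1), $\mathcal M\models\mathsf B\Sigma^0_2$, so Sections 2 and 3 apply.

Any infinite sets $A,B$ have infinite subsets $A',B'$ such that $(A',B')$ has a type. To see this, enumerate them in increasing order as $(a_i)$ and $(b_j)$. Apply $\mathsf{IPT}^2_2$ to the coloring that sends $i<j$ to $c(a_i,b_j)\bmod 2$ if $a_i<b_j$, and to $0$ otherwise. Take $A'=\{a_i:i\in H_1\}$ and $B'=\{b_j:j\in H_2\}$.

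By Lemma 7, choose $0$-ordered sets $A_1,\dots,A_{18}$. Shrinking them finitely many times, arrange that each $(A_j,A_k)$ with $j\ne k$ has a type $\varepsilon_{jk}$. Color $\{j,k\}$ by the parity of $\varepsilon_{jk}+\varepsilon_{kj}$. Every $2$-coloring of the pairs from an $18$-element set has a homogeneous set of size $4$. This contradicts Corollary 9.

Together with (1) and the decomposition $\mathsf{RT}^2_2\leftrightarrow\mathsf{SRT}^2_2+\mathsf{COH}$, this proves $\mathsf{IPT}^2_2\to\mathsf{RT}^2_2$.

### $\mathsf{RKL}^{(1)}$ implies $\mathsf{IPT}^2_2$

We include this known implication for completeness. Given $\varphi:[\mathbb N]^2\to2$, apply $\mathsf{RKL}^{(1)}$ to the set of strings $\langle\varphi(0,y),\dots,\varphi(y-1,y)\rangle$. We obtain an infinite $H$ and a color $i$ such that
$$\forall m\ \exists y>m\ \forall x\in H\cap[0,m]\ \ \varphi(x,y)=i. \tag{2}$$
Recursively choose $x_0<y_0<x_1<y_1<\cdots$, where $x_t\in H$ and $y_t$ witnesses (2) for $m=x_t$. Then $\{x_t:t\in\mathbb N\}$ and $\{y_t:t\in\mathbb N\}$ solve $\mathsf{IPT}^2_2$ for $\varphi$.

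Since $\mathsf{RT}^2_2\to\mathsf{RKL}^{(1)}$ and $\mathsf{RKL}^{(<\omega)}\to\mathsf{RKL}^{(1)}$ by [F], part (a) follows.

### $\mathsf{EM}$ implies $\mathsf{COH}$

Kreuzer [K] showed that $\mathsf{EM}$ implies $\mathsf B\Sigma^0_2$. Here is a short argument. Given $\psi:\mathbb N\to k$, orient each pair $x<y$ forward exactly when $\psi(x)=\psi(y)$. In a transitive set, each color occupies an interval. If the set is infinite and all these intervals are finite, we can pick $k+1$ elements of distinct colors, which is impossible.

So suppose that $\mathcal M\models\mathsf{RCA}_0+\mathsf{EM}+\neg\mathsf{COH}$. Again Sections 2 and 3 apply. For $x<y$, put $x\to y$ if $c(x,y)$ is odd, and $y\to x$ otherwise. Let $H$ be an infinite transitive set. Write $A\to B$ if $x\to y$ for all $x\in A$ and $y\in B$.

We claim that any disjoint infinite $A,B\subseteq H$ have infinite subsets $A',B'$ with $A'\to B'$ or $B'\to A'$. Apply Lemmas 7 and 8 with $N=0$ and with $a=b$ the increasing enumeration of $A$. Some $d_j$ is odd. Hence there is $x\in A$ such that $c(x,y)$ takes each parity for infinitely many $y\in A$. Both
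$$A^-=\{y\in A:y\to x\}\quad\text{and}\quad A^+=\{y\in A:x\to y\}$$
are therefore infinite. Define $B^-$ and $B^+$ in the same way; at least one is infinite. By transitivity, $A^-\to B^+$ and $B^-\to A^+$. This proves the claim.

Choose $0$-ordered sets $A_1,\dots,A_4\subseteq H$. By the claim, shrink them so that $A_j\to A_k$ or $A_k\to A_j$ whenever $j\ne k$. If $A_j\to A_k$, then $(A_j,A_k)$ has type $1$ and $(A_k,A_j)$ has type $0$. So every sum $\varepsilon_{jk}+\varepsilon_{kj}$ equals $1$, contradicting Corollary 9. ∎

## 5. Proof of Theorem 2

Return to the setting of Section 2, and assume in addition that $\mathcal M\models\mathsf I\Sigma^0_2$. This lets us apply Lemma 8 inside any given pair of infinite sets.

**Lemma 10.** *For all infinite $A,B$ there are an infinite $A'\subseteq A$, sequences $y,y'$ in $B$, and an odd integer $d$ such that*
$$c(x,y'_u)=c(x,y_u)+d\qquad(x\in A',\ u>x).$$

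*Proof.* By Lemma 5 and the $\Pi^0_2$ least number principle, there is a least $N$ at which $A,B$ merge, and it is admissible. Choose sequences $a$ in $A$ and $b$ in $B$ with $a\sim_N b$.

If $N>0$, let $t_0$ witness that $A,B$ do not merge at $N-1$. Thin $a,b$ along a common set of indices so that all terms exceed $t_0$ and the strings $\alpha=\widehat{a_t}\restriction(t_0+1)$ and $\beta=\widehat{b_t}\restriction(t_0+1)$ are constant. By the choice of $t_0$, these strings differ in a row $\ge N-1$.

In either case $(a,b)$ is $N$-aligned. Apply Lemmas 7 and 8, and choose $j$ with $d_j$ odd. ∎

**Lemma 11.** *For all infinite $A,B$ and every standard $k$, there is an infinite $A'\subseteq A$ such that, for each $x\in A'$, the value $c(x,y)$ lies in each residue class modulo $2^k$ for infinitely many $y\in B$.*

*Proof.* Consider systems consisting of an infinite $A'\subseteq A$, sequences $y^1,\dots,y^m$ in $B$, and integers $\delta_1=0,\delta_2,\dots,\delta_m$ such that
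$$c(x,y^j_u)=c(x,y^1_u)+\delta_j\qquad(x\in A',\ u>x,\ 1\le j\le m).$$
There is a trivial system with $m=1$.

Given a system, let $D$ be the set of residues of the $\delta_j$ modulo $2^k$. Apply Lemma 10 to $A'$ and the range of $y^1$. We obtain an infinite $A''\subseteq A'$, strictly increasing functions $v,v'$, and an odd $d$ with
$$c(x,y^1_{v'(u)})=c(x,y^1_{v(u)})+d\qquad(x\in A'',\ u>x).$$
Since $v(u),v'(u)\ge u$, the sequences $y^j\circ v$ and $y^j\circ v'$ form a system on $A''$ with residue set $D\cup(D+d)$.

As $d$ generates $\mathbb Z/2^k\mathbb Z$, this set is strictly larger than $D$ unless $D$ already contains every residue. After fewer than $2^k$ steps we reach a system containing every residue. For that system, the values $c(x,y^j_u)$ cover all residues for each $x\in A'$ and each $u>x$. Since $y^j_u\ge u$, the lemma follows. ∎

Define $f(x,y)$ to be the exponent of the largest power of $2$ dividing $c(x,y)+1$. We use the formula from Case 1 of Lemma 5, so $f$ is $R$-computable and depends only on $R$. Also $f(x,y)\le x$.

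Let $X\ge_T R$ compute no $R$-cohesive set, and take $\mathcal M=\{Y:Y\le_T X\}$. If $i<k$ and $c(x,y)\equiv2^i-1\pmod{2^k}$, then $f(x,y)=i$. So Lemma 11 gives part (a).

For part (b), let $H$ be infinite and $X$-computable, and let $q:[r]^2\to k$. Start with $B_0=\dots=B_{r-1}=H$, and do the following at each step $i<r$.

1. Apply part (a) to $B_i$ and each of $B_{i+1},\dots,B_{r-1}$ in turn, shrinking $B_i$ each time.
2. Pick $x_i$ in the resulting set.
3. For each $j>i$, replace $B_j$ by $\{y\in B_j:y>x_i,\ f(x_i,y)=q(i,j)\}$.

The new sets $B_j$ are infinite and $X$-computable. The elements $x_0<\dots<x_{r-1}$ realize $q$. ∎

## 6. Proof of Theorem 3

Let $f$ be the coloring just constructed, and consider the tree
$$T=\{\tau\in\mathbb N^{<\mathbb N}:\ \exists y\ge|\tau|\ \forall x<|\tau|\ \ f(x,y)=\tau(x)\}.$$
It is infinite and $R'$-computable, and its members satisfy $\tau(x)\le x$. Every degree that is PA over $R'$ therefore computes a path through $T$. In particular, there is a $\Delta^0_3(R)$ path $g$. For every $m$ there are arbitrarily large $y$ with $f(x,y)=g(x)$ for all $x\le m$.

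Let $H$ be infinite and let $i\notin g[H]$. Then $X=H\oplus R$ can search for $y_0<y_1<\cdots$ such that $y_t>t$ and
$$f(x,y_t)\ne i\qquad\text{for all }x\in H\cap[0,t].$$
Put $B=\{y_t:t\in\mathbb N\}$. For each $x\in H$, only finitely many $y\in B$ satisfy $f(x,y)=i$. So the conclusion of Theorem 2(a) fails for $H$, $B$ and $k=i+1$. Hence $X$ computes an $R$-cohesive set.

For the last assertion, let $R$ list the primitive recursive sets and put $A=g^{-1}(0)$. On a subset of $A$ the function $g$ omits $1$, and on a subset of the complement it omits $0$. So every infinite subset of either side computes a p-cohesive set. By [JS], its jump has PA degree over $\emptyset'$. ∎

## 7. Consequences

The thin set theorem $\mathsf{TS}^2$ says that every $\varphi:[\mathbb N]^2\to\mathbb N$ omits a color on some infinite set. The free set theorem $\mathsf{FS}^2$ asks for an infinite $H$ with $\varphi(x,y)\notin H\setminus\{x,y\}$ for all $x<y$ in $H$. For a finite pattern $q$ with values below $k$, let $\mathsf{RT}^2_k(q)$ say that every $k$-coloring of pairs has an infinite set not realizing $q$.

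**Corollary 12.** *$\mathsf{COH}$ is computably reducible to each of*
$$\mathsf{IPT}^2_2,\quad \mathsf{RKL}^{(1)},\quad \mathsf{RT}^2_k(q),\quad \mathsf{EM},\quad \mathsf{TS}^2,\quad \mathsf{FS}^2,\quad \mathsf D^3_2.$$
*Hence there is an $\omega$-model of $\mathsf{SRT}^2_2$ in which all of these fail.*

*Proof.* Given $R$, take $f$ from Theorem 2.

* An $\mathsf{IPT}^2_2$-solution for $\min(f,1)$ violates the conclusion of Theorem 2(a). By Section 4, a solution to the associated instance of $\mathsf{RKL}^{(1)}$ computes such a solution relative to $R$.
* For $\mathsf{RT}^2_k(q)$, use $\min(f,k-1)$ and Theorem 2(b).
* For $\mathsf{EM}$, view $\min(f,1)$ as a tournament. A transitive set omits the pattern of a $3$-cycle.
* A thin set for $f$ omits a pattern on two points. If $H$ is free for $f$, then $H\setminus\{\min H\}$ omits the color $\min H$.
* For $\mathsf D^3_2$, use $g^{-1}(0)$ from Theorem 3.

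For the last statement, take the $\omega$-model of $\mathsf{SRT}^2_2+\neg\mathsf{COH}$ from [MP2]. ∎

Flood also asked whether $\mathsf D^n_2$ implies $\mathsf{COH}$ for some $n$. Given $\Sigma^0_2$ induction, and in particular in $\omega$-models, the next corollary and [MP2] show that the least such $n$ is $3$.

**Corollary 13.** *Over $\mathsf{RCA}_0+\mathsf I\Sigma^0_2$, each $\mathsf{RT}^2_k(q)$ implies $\mathsf{COH}$, and $\mathsf D^3_2$ implies $\mathsf{RT}^2_2$.*

*Proof.* For a fixed standard pattern, the argument of Section 5 works in any model of $\mathsf{RCA}_0+\mathsf I\Sigma^0_2+\neg\mathsf{COH}$. This gives the first claim.

For the second, let $\varphi:[\mathbb N]^2\to2$. For each $m$, take the lexicographically least $\tau\in2^m$ such that infinitely many $y$ satisfy $\varphi(x,y)=\tau(x)$ for all $x<m$. By $\mathsf I\Sigma^0_2$ these strings exist, and they form a $\Delta^0_3$-definable path. An infinite set on which this path is constant satisfies (2). So $\mathsf D^3_2$ implies $\mathsf{IPT}^2_2$, and Theorem 1 applies. ∎

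Finally, Liu's PA avoidance theorem for the pigeonhole principle fails at every finite jump.

**Corollary 14.** *For each $n\ge1$ there is a $\Delta^0_{n+2}$ set $A$ such that $H^{(n)}$ has PA degree over $\emptyset^{(n)}$ for every infinite subset $H$ of $A$ or of its complement.*

*Proof.* Put $Z=\emptyset^{(n-1)}$. Apply Theorem 3 to the family of sets primitive recursive in $Z$, and let $A=g^{-1}(0)$. By the relativized theorem of [JS], $(H\oplus Z)'$ has PA degree over $Z'$. It is computable from $H^{(n)}$. ∎

We have not determined whether $\mathsf I\Sigma^0_2$ can be removed from Corollary 13, whether $\mathsf{TS}^2$ implies $\mathsf{COH}$ over $\mathsf{RCA}_0$ alone, or whether the set in Theorem 3 can be $\Sigma^0_2$.
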